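\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\dd}{\mathrm d}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cL}{\mathcal L}
\newcommand{\cF}{\mathcal F}
\newcommand{\cP}{\mathcal P}
\newcommand{\cC}{\mathcal C}
\newcommand{\cK}{\mathcal K}
\DeclareMathOperator{\Pf}{Pf}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\diag}{diag}

\begin{document}
\title[Metrisability is decided on the boundary]{Metrisability of a projective structure is decided on the boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
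We give a necessary and sufficient condition for a projective structure in dimension $n\geq3$ to contain a Levi-Civita connection. The manifold is assumed compact, with strictly convex boundary and a strictly convex function. The structure is then Riemannian metrisable if and only if its scattering map, which sends the entry direction of a geodesic to its exit direction, is symplectic for some inner product along the boundary. The metric is given by an explicit formula. Neither analyticity nor genericity of the curvature is assumed. We also prove a version for every signature, and a local version which uses only short geodesics.
\end{abstract}
\maketitle
\tableofcontents

\section{Projective structures and their scattering maps}

\subsection{The problem}
Two torsion-free connections on an $n$-dimensional manifold $M$ have the same unparametrised geodesics exactly when their difference is
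\begin{equation}\label{proj}
(X,Y)\longmapsto A(X)Y+A(Y)X
\end{equation}
for a 1-form $A$. A class $[\nabla]$ of such connections is a \emph{projective structure}. It is \emph{metrisable} if it contains the Levi-Civita connection of a metric, of any signature. All objects below are smooth up to the boundary, and connections are extended slightly beyond it when needed.

This article answers the following question:

\smallskip
`Can one tell whether $[\nabla]$ is metrisable by watching only how its geodesics enter and leave $M$?'
\smallskip

Metrisability was reduced to a linear system of PDEs by Liouville and Sinjukov \cite{liu,sin}, and the system was prolonged in \cite{mik,em}. Its integrability conditions were worked out for surfaces in \cite{bde}. For $n\geq3$, Nurowski \cite{nur} derived algebraic obstructions, showed that they are not sufficient, and gave a procedure whose last steps solve the remaining PDEs. Obstructions in dimension three are studied further in \cite{de}, and a variational approach is taken in \cite{met}. Curvature obstructions are local, and even on a ball no local condition decides the problem (Example 1 in Section \ref{examples}). Our criterion is global and does not involve curvature.

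\subsection{The scattering map}
We call a function $\varphi$ \emph{strictly convex} if $(\nabla\nabla\varphi)(v,v)>0$ for all $v\neq0$ with $\dd\varphi(v)=0$. The boundary of a closed domain is strictly convex at a point if a defining function, negative inside, has this property there. Both notions depend only on $[\nabla]$.

\begin{definition}
A compact connected projective manifold $(M,[\nabla])$ with boundary is \emph{convex} if $\partial M$ is strictly convex and $M$ carries a strictly convex function.
\end{definition}

Small coordinate balls in any projective manifold are convex. Convexity survives $C^0$-small changes of the connection, and it allows conjugate points. It excludes trapped geodesics: the maximum of $\varphi$ on the limit set of such a geodesic would be a local maximum along a geodesic. So every maximal geodesic is a segment transversal to $\partial M$ at both ends, or a single point.

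Let $\Sigma$ be the bundle of oriented directions on $M$, and $\Sigma_\partial$ its restriction to $\partial M$. The \emph{scattering map} $S:\Sigma_\partial\to\Sigma_\partial$ exchanges the initial and final directions of each oriented geodesic, and fixes the directions tangent to $\partial M$.

A \emph{boundary metric} is a nondegenerate symmetric form $g_0$ of constant signature on the rank $n$ bundle $TM|_{\partial M}$. On the set $\Sigma_\partial^*\subset\Sigma_\partial$ of its non-null directions it defines the forms
\[
\alpha=\frac{g_0(v,\dd x)}{|g_0(v,v)|^{1/2}},\qquad \omega_0=\dd\alpha .
\]
For positive definite $g_0$, the inward directions form the open unit ball bundle in $T^*\partial M$, and $\omega_0$ is its canonical symplectic form.

\begin{theorem}\label{main}
Let $(M,[\nabla])$ be convex, $n\geq3$, and let $g_0$ be a boundary metric. The class $[\nabla]$ contains the Levi-Civita connection of a metric $g$ equal to $g_0$ along $\partial M$ if and only if
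\begin{itemize}
\item[(i)] $S$ preserves $\Sigma_\partial^*$ and $S^*\omega_0=\omega_0$, and
\item[(ii)] in case $g_0$ is indefinite, every point of $M$ lies on a geodesic with $g_0(\gamma',\gamma')>0$ at an end, and on one with $g_0(\gamma',\gamma')<0$ at an end.
\end{itemize}
The metric $g$ is unique, and is given by formula \eqref{formula} below.
\end{theorem}

\begin{theorem}\label{local}
Let $n\geq3$, and let $\partial M$ be strictly convex at $p$, with no other assumption on $M$. Suppose that {\rm(i)} holds near the directions tangent to $\partial M$ at $p$. Then near $p$ in $M$ the class $[\nabla]$ contains the Levi-Civita connection of a metric equal to $g_0$ along $\partial M$.
\end{theorem}

The link between variational principles and invariant symplectic forms is classical \cite{dou,cra,alv}. There one requires the geodesics through \emph{every} point to form a Lagrangian family, and one obtains a general Lagrangian. Here the condition is imposed on the boundary only, and the Lagrangian turns out to be a metric.

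The analytic part of our proof adapts the method of Uhlmann and Vasy \cite{uv}, in the semiclassical scaling of Vasy \cite{vas}. That method has been applied to tensors \cite{suv1}, to matrix weights \cite{psuz}, to mixed ray transforms \cite{uz} and to lens rigidity \cite{suv2}. Those works prove uniqueness when a metric is already given. Theorem \ref{main} asserts the existence of a metric. We prove the estimate we need from scratch. The argument does not cover $n=2$, and the global statement needs the convex function.

\subsection{Liouville's equation}
For each positive density $\varepsilon$ there is exactly one $\nabla\in[\nabla]$ with $\nabla\varepsilon=0$. We call such connections \emph{special}. From now on $\nabla$ is special and determinants refer to $\varepsilon$. We associate metrics $g$ with nondegenerate symmetric tensors $\sigma^{ab}$ by
\[
g^{ab}=|\det\sigma|\,\sigma^{ab}.
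\]

\begin{proposition}[\cite{liu,sin,em,nur}]\label{liouville}
The Levi-Civita connection of $g$ lies in $[\nabla]$ if and only if, for some vector field $\mu$,
\begin{equation}\label{met}
\nabla_c\sigma^{ab}=\mu^a\delta^b_c+\mu^b\delta^a_c .
\end{equation}
If \eqref{met} holds at one point, the two connections differ by \eqref{proj} at that point.
\end{proposition}

For the last statement put $A_a=-\sigma_{ab}\mu^b$, where $\sigma_{ab}$ is the inverse of $\sigma^{ab}$. Then \eqref{met} gives $\dd\log|\det\sigma|=-2A$ at the point, and the connection changed by $A$ annihilates $g^{ab}$ there.

For a vector space $V$ and $v\in V$ let $v^\perp\subset V^*$ be the annihilator of $v$. We write $v\odot\mu=v\otimes\mu+\mu\otimes v$.

\begin{lemma}\label{alg}
Let $H\subset V$ be a subspace with $\dim H\geq2$, and let $\tau:H\to S^2V$ be linear. If $\tau(v)|_{v^\perp}=0$ for all $v\in H$, then $\tau(v)=v\odot\mu$ for a unique $\mu\in V$.
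\end{lemma}
\begin{proof}
The polynomial $\tau(v)(\eta,\eta)$ on $H\times V^*$ vanishes on the quadric $\eta(v)=0$. The quadratic form $\eta(v)$ is indefinite of rank at least four, so it divides the polynomial. The quotient is linear in $\eta$ and independent of $v$.
\end{proof}

Thus \eqref{met} says that $\sigma|_{v^\perp}$ is parallel along every geodesic with velocity $v$. Its determinant with respect to the parallel density $\iota_v\varepsilon$ is
\begin{equation}\label{adj}
\det(\sigma|_{v^\perp})=(\operatorname{adj}\sigma)(v,v),
\end{equation}
where $\operatorname{adj}\sigma=(\det\sigma)\,\sigma^{-1}$ is the adjugate. So for a nondegenerate solution we have Painlev\'e's first integral $q$, from which $g$ can be recovered:
\begin{equation}\label{formula}
q=|\det\sigma|\,\sigma^{-1},\qquad g=|\det q|^{-2/(n-1)}\,q .
\end{equation}
Choose $\varepsilon$ equal to the volume density of $g_0$ along $\partial M$. If $g=g_0$ there, then $q(v,v)$ is the value of $g_0(\gamma',\gamma')$ at either end of the geodesic with velocity $v$. This proves uniqueness in Theorem \ref{main}.

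\subsection{Jacobi fields and conserved bivectors}
Let $\gamma$ be an affinely parametrised geodesic with velocity $v$. A prime denotes the covariant derivative along $\gamma$. The operator $Rw=R(w,v)v$ acts on the normal bundle $N=TM/\R v$. Let $\cJ$ be the space of solutions of $J''+RJ=0$ in $N$. It is the tangent space at $\gamma$ to the space of unparametrised geodesics. The Cauchy data $(J,J')\in N\oplus N$ and the density $\iota_v\varepsilon$ give $\cJ$ a volume form, which does not depend on the point of $\gamma$. Pfaffians refer to this volume form.

The dual space $\cJ^*$ consists of the solutions of $\eta''+R^T\eta=0$ in $v^\perp$, acting by $J\mapsto\eta(J')-\eta'(J)$. At each point of $\gamma$ a bivector $\Pi\in\Lambda^2\cJ$ can therefore be written as
\[
\Pi(\eta_1,\eta_2)=a(\eta_1',\eta_2')+b(\eta_1',\eta_2)-b(\eta_2',\eta_1)+c(\eta_1,\eta_2),
\]
with $a,c\in\Lambda^2N$ and $b\in N\otimes N$. The left-hand side is constant along $\gamma$. In matrix notation this means
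\begin{equation}\label{abc}
a'=b^T-b,\qquad b'=aR^T-c,\qquad c'=Rb-b^TR^T .
\end{equation}
Let $s$ be the symmetric part of $b$. The skew part of $b$ is $-\frac12a'$, and $c=\frac12(a''+Ra+aR^T)$. So \eqref{abc} is equivalent to $\cL U=0$, where $U=(s,a)$ and
\begin{equation}\label{L}
\cL U=\begin{pmatrix} s'-\frac12(aR^T-Ra)\\[2pt] a'''+(Ra+aR^T)'+Ra'+a'R^T-2(Rs-sR^T)\end{pmatrix}.
\end{equation}
The \emph{Cauchy data} for this system are $(s,a,a',a'')$.

A tensor $\sigma\in S^2T_xM$ at a point $x$ of $\gamma$ defines the bivector
\[
\Pi_\sigma(\eta_1,\eta_2)=\sigma(\eta_1',\eta_2)-\sigma(\eta_1,\eta_2').
\]
Its Cauchy data at $x$ are $(\sigma|_{v^\perp},0,0,0)$. Up to a universal sign, its Pfaffian is \eqref{adj}.

\begin{definition}
A section $\sigma_0$ of $S^2TM|_{\partial M}$ is \emph{conserved} along $\gamma$ if $\Pi_{\sigma_0}$ is the same element of $\Lambda^2\cJ$ at the two ends of $\gamma$.
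\end{definition}

\begin{remark}\label{sym}
A nondegenerate solution $\sigma$ of \eqref{met} satisfies $R\sigma=\sigma R^T$ on $v^\perp$. Indeed, this is true for the Levi-Civita connection, and a projective change alters $R$ on $N$ by a multiple of the identity. Hence $(\sigma|_{v^\perp},0)$ solves $\cL U=0$, and $\sigma|_{\partial M}$ is conserved.
\end{remark}

\subsection{Short geodesics}
The following use of Whitney's theorem is standard, see \cite{pu}.

\begin{lemma}\label{fold}
Let $v_0$ be a direction tangent to $\partial M$ at a point of strict convexity. A smooth $S$-invariant function or 2-form on $\Sigma_\partial$ near $v_0$ is the pull-back of a smooth one on the space of nearby geodesics. If $\sigma_0$ is conserved along these geodesics, the bivectors it defines depend smoothly on the point of $\Sigma$ near $v_0$.
\end{lemma}
\begin{proof}
Along each nearby geodesic, a defining function of $\partial M$ has a nondegenerate minimum. The Morse lemma with parameters gives coordinates $(y,r,t)$ in which the geodesics are the $t$-lines and $\Sigma=\{t^2\leq r\}$. Then $(y,t)$ are coordinates on $\Sigma_\partial$, and $S(y,t)=(y,-t)$. A smooth even function of $t$ is a smooth function of $t^2$, also with parameters \cite{whi}. This settles functions. It also settles 2-forms, because the coefficients of $\dd t\wedge\dd y^i$ are odd and $2t\,\dd t=\dd r$. For bivectors, parametrise the geodesics smoothly and take components in the frame of $\cJ$ given by $(y,r)$.
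\end{proof}

\section{When does a symplectic scattering map come from a metric?}

\subsection{Reduction to a linear condition}
\begin{proposition}\label{linear}
Let $n\geq 3$, let $\varepsilon$ be the volume density of $g_0$ along $\partial M$, and put $\sigma_0=g_0^{-1}$. If {\rm(i)} holds, then $\sigma_0$ is conserved along all geodesics. Under the hypothesis of Theorem \ref{local}, it is conserved along the short geodesics near $p$.
\end{proposition}
\begin{proof}
Extend $g_0$ to a metric $g$ near $\partial M$, and let $D$ be the difference between its Levi-Civita connection and $\nabla$. Let $v$ be non-null and transversal to $\partial M$. Varying the geodesic identifies $T_v\Sigma_\partial$ with $\cJ$, and $\dd S$ with the identity of $\cJ$. Let $g^\perp$ be the form on $N$ obtained from $g$ on the orthogonal complement of $v$. Differentiating $\alpha$, we get
\[
\omega_0(J_1,J_2)=\frac{g^\perp\big(J_1'+D(J_1,v),J_2\big)-g^\perp\big(J_2'+D(J_2,v),J_1\big)}{|g(v,v)|^{1/2}},
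\]
where the values of $J_i$ are represented by vectors tangent to $\partial M$. The inverse of $g^\perp$ is $\sigma_0|_{v^\perp}$, and $|\det g^\perp|=|g(v,v)|^{-1}$. Hence
\begin{equation}\label{pf}
|\Pf\omega_0|=|g_0(v,v)|^{-(n+1)/2}.
\end{equation}
With the appropriate sign convention for the inverse, the bivector
\[
\Pi=|\Pf\omega_0|^{1/(n+1)}\,\omega_0^{-1}
\]
has $a=0$ and $b=\sigma_0|_{v^\perp}$ at the boundary point. If $D$ has the form \eqref{proj} at this point, the terms with $D$ cancel and $c=0$. By (i), $\Pi$ is the same at both ends of the geodesic. So it is enough to show that some extension $g$ has $D$ of the form \eqref{proj} along $\partial M$. Conservation then follows for non-null ends, and by continuity for all.

Let $v$ be non-null and tangent to $\partial M$. By Lemma \ref{fold}, $\omega_0$ comes from a smooth 2-form on the space of nearby geodesics. By \eqref{pf} and continuity this form is nondegenerate. So $a,b,c$ are smooth up to the boundary near $v$, and the equalities $a=0$, $b=\sigma_0|_{v^\perp}$ hold on all of $\Sigma_\partial$ near $v$. At $v$ the geodesic spray is tangent to $TM|_{\partial M}$. The second equation in \eqref{abc} therefore gives
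\[
(\nabla_v\sigma_0)|_{v^\perp}=-c .
\]
The left side is symmetric and the right side is skew, so both vanish.

Non-null vectors are dense in each $T_x\partial M$, because $n\geq3$. By Lemma \ref{alg} there is a smooth $\mu$ with $\nabla_v\sigma_0=v\odot\mu$ for all $v\in T\partial M$. Choose a transversal field $\nu$, and extend $\sigma_0$ to $\sigma$ so that $\nabla_\nu\sigma=\nu\odot\mu$ on $\partial M$. Then \eqref{met} holds along $\partial M$. By Proposition \ref{liouville}, the associated metric is the extension we wanted.
\end{proof}

\subsection{Polynomial solutions and polynomial sources}
A conserved $\sigma_0$ gives a solution $U=(s,a)$ of $\cL U=0$ along each geodesic, hence a function of the point and of $v$. We must show that it has the form $(\sigma|_{v^\perp},0)$, with $\sigma$ independent of $v$.

Let $V$ be a tangent space. We identify $a\in\Lambda^2(V/\R v)$ with $a\wedge v\in\Lambda^3V$. With this convention $U$ is unchanged when $v$ is multiplied by any nonzero number, because \eqref{L} is homogeneous. In particular $U$ is even in $v$. Put
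\[
\cK=\{\kappa\in\Lambda^3V:\ \kappa\wedge v=0\text{ for all }v\},\qquad \cF=S^2V\oplus\cK .
\]
Thus $\cK=0$ for $n\geq4$, and $\cK=\Lambda^3V$ for $n=3$. We regard $(\sigma,\kappa)\in\cF$ as the function $v\mapsto(\sigma|_{v^\perp},\kappa)$.

Let $\cP$ be the finite-dimensional space of functions $v\mapsto(\tau(v)|_{v^\perp},\rho(v))$, where $\tau:V\to S^2V$ is linear and $\rho:V\to\Lambda^3V$ is cubic with $\rho(v)\wedge v=0$. Both $\cF$ and $\cP$ define vector bundles over $M$, which we complexify when necessary.

\begin{lemma}\label{source}
$\cL$ maps sections of $\cF$ to sections of $\cP$.
\end{lemma}
\begin{proof}
For $(\sigma,0)$ this is clear. Let $n=3$ and $a\wedge v=\kappa$. Since $N$ has rank two, $Ra+aR^T=\mathrm{Ric}(v,v)\,a$, so the second component of \eqref{L} is cubic. The first component, evaluated on $(\eta,\eta)$, is $-a(\eta,R^T\eta)$. Regard $\varepsilon$ locally as a volume form and $\kappa$ as a scalar. Write $\eta(R(w_1,w_2)v)=\varepsilon(u,w_1,w_2)$, where the vector $u$ is bilinear in $\eta$ and $v$. In a unimodular basis with last vector $v$ one finds $a(\eta,R^T\eta)=\kappa\,\eta(u)$ for $\eta\in v^\perp$. This is linear in $v$.
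\end{proof}

\begin{lemma}\label{div}
Let $f\in\cP$, and let $\zeta\neq0$ be a real covector. Suppose that along the hyperplane $\zeta(v)=0$ the first component of $f$ vanishes, and the second vanishes together with two derivatives. Then $f=(\zeta(v)\,\sigma|_{v^\perp},\ \zeta(v)^3\kappa)$ with $(\sigma,\kappa)\in\cF$.
\end{lemma}
\begin{proof}
By Lemma \ref{alg}, $\tau(v)-v\odot\mu$ vanishes on the hyperplane for some $\mu$, so it equals $\zeta(v)\sigma$. The cubic $\rho$ equals $\zeta(v)^3\kappa$, and $\rho(v)\wedge v=0$ gives $\kappa\in\cK$.
\end{proof}

\subsection{The flat model}
On $V=\R\times\R^{n-1}$, with points $Z=(X,Y)$, consider the connection whose geodesics satisfy
\begin{equation}\label{model}
X''=2|Y'|^2,\qquad Y''=0 .
\end{equation}
It is invariant under translations. It is also flat, with affine coordinates $X_0=X-|Y|^2$ and $Y$, so that $\cL U=(s',a''')$. We take initial velocities $v=(\Lambda,e)$ in the cylinder $\cC=\R\times S^{n-2}$. For a source $f$ with values in $\cP$, the solution of $\cL U=f$ which decays in the forward direction is
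\begin{equation}\label{green0}
G^0f(Z,v)=-\int_0^\infty\diag(1,T^2/2)\,\Theta_T f(\gamma(T),\gamma'(T))\,\dd T .
\end{equation}
Here $\gamma(T)=Z+(\Lambda T+T^2,Te)$, and $\Theta_T$ is parallel transport back to $Z$.

A \emph{test function} $\chi$ is a smooth compactly supported section over $\cC$ of the bundle dual to one of the two components of $U$. Its \emph{order} is $m=1$ if it pairs with $s$, and $m=3$ if it pairs with $a$. Fix a linear map $\pi$, from functions $(s,a)$ on $\cC$ to $\cF$, which is the identity on $\cF$ and whose coordinates are integrals against finitely many test functions. We choose it to treat the two components separately. A test function is \emph{admissible} if it is odd in $v$, or is one of those defining $\pi$. Thus $U$ is annihilated by all admissible test functions exactly when it is even and $\pi U=0$. Put
\[
I^0_\chi F(Z)=e^{X}\int_\cC\big\langle\chi(v),G^0(e^{-X}F)(Z,v)\big\rangle\,\dd v .
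\]

The substitution $\varrho=T$, $\ell=\Lambda+T$, $\theta=e$ brings $I^0_\chi$ to the form
\begin{equation}\label{op}
\Op_m(k)F(Z)=\int\varrho^{m-1}k(Z,\varrho,\ell,\theta)\,F(X+\varrho\ell,Y+\varrho\theta)\,\dd\varrho\,\dd\ell\,\dd\theta .
\end{equation}
Its amplitude $k=k^0_\chi$ is independent of $Z$. It is built linearly from $e^{-\varrho\ell}\chi(\ell-\varrho,\theta)$ with polynomial coefficients, and so belongs to the Schwartz space $\mathcal S$ of $[0,\infty)\times\R\times S^{n-2}$.

\begin{lemma}\label{symbol}
Let $m\geq1$, and let $k$ and all its $Z$-derivatives be bounded in $\mathcal S$. Then $\Op_m(k)$ has a symbol of class $S^{-m}_{1,0}$. Its norm as an operator $L^2\to H^m$ is bounded by finitely many seminorms of $k$.
\end{lemma}
\begin{proof}
In the variable $W=(\varrho\ell,\varrho\theta)$ the kernel is $\varrho^{m-n}k$. We have $|W|=\varrho\langle\ell\rangle$, and $k$ decays rapidly in $\ell$ and $\varrho$. So the kernel is smooth for $W\neq0$, and its derivatives $\partial_Z^\alpha\partial_W^\beta$ are $O(|W|^{m-n-|\beta|}\langle W\rangle^{-j})$ for every $j$. A dyadic decomposition in $W$ gives the symbol estimates. The last claim is the Sobolev continuity of such operators \cite[\S18.1]{hor}.
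\end{proof}

\begin{proposition}\label{elliptic}
For $n\geq3$ there are admissible test functions $\chi_1,\dots,\chi_d$, of orders $m_j$, such that for all $F\in L^2(\R^n,\cP)$
\[
\|F\|_{L^2}\leq C\sum_{j}\|I^0_{\chi_j}F\|_{H^{m_j}} .
\]
\end{proposition}
\begin{proof}
Each $I^0_\chi$ is a Fourier multiplier, with symbol $p_\chi(\zeta)\in\cP^*$. Write
\[
k^0_\chi(\varrho,v)=e^{-\varrho}k^0_\chi(0,v)+\varrho\,k_1(\varrho,v),\qquad k_1\in\mathcal S .
\]
By Lemma \ref{symbol} the second term contributes $O(|\zeta|^{-m-1})$ to the symbol. The first contributes $-i^m\int\langle\chi,f\rangle(\zeta(v)+i)^{-m}\dd v$ to $p_\chi(\zeta)f$. Zero is a regular value on $\cC$ of every nonzero linear function. So $\langle\zeta\rangle^mp_\chi(\zeta)$ extends continuously to the radial compactification of $\R^n$. Its value at infinity in a unit direction $\zeta$ is
\begin{equation}\label{infty}
f\longmapsto-i^m\int_\cC\langle\chi,f\rangle\,(\zeta(v)+i0)^{-m}\,\dd v .
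\end{equation}
We show that at each point of the compactification the admissible symbols have no common kernel. By compactness, finitely many of them then have this property uniformly, and Plancherel's theorem finishes the proof.

\emph{Points at infinity.} Let $f=(f_1,f_3)$ be in the common kernel, with components labelled by their orders. Then the pair of distributions $f_m\,(\zeta(v)+i0)^{-m}$ is even and is annihilated by $\pi$. Since $f_m$ and $m$ are odd, evenness says that
\[
f_m\,(\zeta(v)+i0)^{-m}=f_m\,(\zeta(v)-i0)^{-m},\qquad\text{that is,}\qquad f_m\,\delta^{(m-1)}(\zeta(v))=0 .
\]
By homogeneity and continuity, Lemma \ref{div} applies. Our pair of distributions is therefore an element $(\sigma,\kappa)$ of $\cF$. It is annihilated by $\pi$, so it is zero, and $f=0$.

\emph{Finite points.} Let $f$ be in the common kernel at $\zeta=(\zeta_0,\zeta')$. Put $w=-1+i\zeta_0$ and $U=G^0(e^{wX+i\zeta'\cdot Y}f)$. Then $U(0,\cdot)$ is even and annihilated by $\pi$. By translation invariance $U(Z,\cdot)$ is even for all $Z$.

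Now pass to the affine coordinates $(X_0,Y)$ and their frame. The source becomes $e^{wX_0}f_0(Y)$, where $f_0$ is a $\cP$-valued polynomial times $e^{w|Y|^2+i\zeta'\cdot Y}$. The solution becomes $e^{wX_0}U_0(Y,v)$. For $v=(\lambda,e)$ with $e\neq0$, the function $U_0$ and its derivatives have Gaussian decay in $Y$, locally uniformly in $v$. On the half-space $Y\cdot e\geq0$ this follows from \eqref{green0}, and on the other half-space from evenness.

So the Fourier transform $\widehat U_0(\xi,v)=(\hat s,\hat a)$ in $Y$ is entire in $\xi$ and smooth in $v$. With the complex covector $\varpi=(w,i\xi)$, the equation $\cL U=f$ reads
\[
\big(\varpi(v)\,\hat s,\ \varpi(v)^3\,\hat a\big)=\hat f_0(\xi)(v).
\]
For $\xi\in-iw\,\R^{n-1}$ the covector $\varpi$ is a multiple of a real one. Lemma \ref{div} then gives $\widehat U_0(\xi,\cdot)\in\cF$. These $\xi$ form a maximal totally real subspace, so the same holds for all $\xi$. By Fourier inversion $U(0,\cdot)\in\cF$. Since $\pi U(0,\cdot)=0$, we get $U=0$ and $f=0$.
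\end{proof}

\subsection{Comparison with the model}\label{compare}
Let $\Omega$ be a closed domain in a projective manifold, strictly convex at $p\in\partial\Omega$. In suitable normal coordinates at $p$ it is given by $x_0\leq-2|y|^2+O(|y|^3)$. We use the coordinates $z=(x,y)$ with $x=x_0+|y|^2$. The geodesics through $0$ with $x'=0$ have $x''=2|y'|^2$ there. Fix a closed ball $B$ about $0$, so small that $x$ is strictly convex on $B$, geodesics leave $B$ in bounded time, and $x<0$ on $\Omega\cap B\setminus\{0\}$.

Take $z$ near $0$, and the geodesic $\gamma$ from $z$ with velocity $(\lambda,e)$, where $|e|=1$ and $\lambda$ is small. Write $\gamma(t)-z=(rl,r\theta)$ with $|\theta|=1$. For $0\leq t\leq t_0$, with $t_0$ small and fixed, $(t,\lambda,e)\mapsto(r,l,\theta)$ is a diffeomorphism onto its image. Its inverse has the form
\begin{equation}\label{inverse}
t=r(1+r\beta_0),\qquad\lambda=l-r\beta_1,\qquad e=\theta+r\beta_2 .
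\end{equation}
Here and below the $\beta_j$ are smooth functions of $(z,r,l,\theta)$. We have $\beta_1=1$ at $z=0$, $r=l=0$, and we may assume $\beta_1\geq\frac12$. Then $x(\gamma(t))\geq x(z)+r\lambda+r^2/2$. So for small $z$ and $\lambda$ the geodesic lies outside $\Omega$ when $t_0/2\leq t\leq t_0$.

For small $h>0$ introduce the scaled variables
\[
Z=(X,Y)=\Big(\frac xh,\frac y{\sqrt h}\Big),\qquad (T,\Lambda,\varrho,\ell)=\frac{(t,\lambda,r,l)}{\sqrt h}.
\]
Tensor components and Sobolev norms now refer to the coordinates $Z$. In the parameter $T$ the initial velocity is $v=(\Lambda,e)\in\cC$, and the displacement is $(\varrho\ell,\varrho\theta)$. Put
\begin{equation}\label{green}
Gf(Z,v)=-\int_0^\infty\vartheta(t)\,E(T)\,\Theta_Tf(\gamma(T),\gamma'(T))\,\dd T .
\end{equation}
The cut-off $\vartheta$ equals $1$ for $t\leq t_0/2$ and vanishes near $t_0$ and beyond. The matrix $E(T)$ sends $(\tau,\rho)$ to $U(0)$, where $U$ solves $\cL U=0$ in a parallel frame, with Cauchy data $(\tau,0,0,\rho)$ at time $T$. If $f$ is supported in $\Omega\cap B$, then $Gf$ is the solution of $\cL U=f$ which vanishes at $t=t_0$ with its Cauchy data.

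For small $\delta>0$ let $B_\delta=\{|z|<\delta\}$. Let $\psi(z)$ be a cut-off equal to $1$ on $B_{3\delta/2}$ and supported in $B_{2\delta}$. Define
\[
I_\chi F(Z)=\psi\,e^X\int_\cC\big\langle\chi(v),G(e^{-X}F)(Z,v)\big\rangle\,\dd v .
\]

\begin{lemma}\label{close}
For a test function $\chi$ of order $m$, and small $h$,
\[
\|I_\chi-\psi I^0_\chi\|_{L^2\to H^m}\leq C\delta+C_\delta\sqrt h,
\]
with $C$ independent of $\delta$.
\end{lemma}
\begin{proof}
Changing variables by \eqref{inverse}, we get $I_\chi=\psi\Op_m(k)$. We claim that $k$ is a smooth function of $(z,\sqrt h)$ near $(0,0)$ with values in $\mathcal S$, equal to $k^0_\chi$ at $(0,0)$. Apart from $e^{-\varrho\ell}\chi(\ell-\varrho\beta_1,e)$, its factors are as follows.

The Jacobian, the cut-off $\vartheta$ and the ratio $T/\varrho$ are smooth functions of $(z,\sqrt h\varrho,\sqrt h\ell,\theta)$. They equal $1$ for $h=0$.

The velocity at time $T$ is $(\Lambda+T\beta_3,\ e+\sqrt h\,T\beta_4)$. In unscaled components parallel transport is $1+t\beta_5$. In scaled components, its block from $Y$ to $X$ is therefore $T$ times the corresponding block of $\beta_5$. The other blocks differ from those of the identity by smooth multiples of $\sqrt h\,T$. At $z=0$, $h=0$ only the Christoffel symbols $\Gamma^x_{y^iy^j}(0)=-2\delta_{ij}$ survive. So we recover the velocity and the parallel transport of \eqref{model}.

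Scaling the velocity multiplies $R$ by $h$, and scaling the frame multiplies its entries by at most $h^{-1/2}$. So in a parallel frame $R$ is $\sqrt h$ times a smooth function of $\sqrt h$ and the unscaled variables. By Gronwall's inequality, $E$ and all its derivatives are $O(e^{CT})$, and $E=\diag(1,T^2/2)$ for $h=0$. The Cauchy data defining $E$ have $a=a'=0$. Hence the second row of $E$ is divisible by $T^2$, and by Taylor's formula the quotient obeys the same bounds. This accounts for the factor $\varrho^{m-1}$ in \eqref{op} when $m=3$.

Thus all these factors, with all derivatives in $(z,\sqrt h,\varrho,\ell,\theta)$, are $O(e^{C\varrho})$ on the support of $\chi(\ell-\varrho\beta_1,e)$. On this support $|\ell|\leq C(1+\varrho)$ and $e^{-\varrho\ell}\leq Ce^{-\varrho^2/4}$, because $\beta_1\geq\frac12$. The claim follows.

Since $z=(hX,\sqrt hY)$, each $Z$-derivative gains a factor $\sqrt h$. Every seminorm of $\psi(k-k^0_\chi)$ is therefore at most $C\delta+C_\delta\sqrt h$. Apply Lemma \ref{symbol}.
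\end{proof}

Suppose that $F$ is supported in $B_\delta$. In the coordinates $Z$ its support is at distance at least $\delta/(2\sqrt h)$ from that of $1-\psi$. The kernel of $I^0_\chi$ is smooth and rapidly decreasing away from the diagonal. So $\|(1-\psi)I_\chi^0F\|_{H^m}=o(1)\|F\|_{L^2}$ as $h\to0$. Together with Proposition \ref{elliptic} and Lemma \ref{close}, this gives the following.

\begin{corollary}\label{estimate}
There is $\delta>0$ such that, for all small $h$ and all $F\in L^2$ supported in $B_\delta$,
\[
\|F\|_{L^2}\leq C\sum_j\|I_{\chi_j}F\|_{H^{m_j}} .
\]
The operators $I_{\chi_j}:L^2\to H^{m_j}$ are bounded uniformly in $h$.
\end{corollary}

\subsection{Propagation from the boundary}
\begin{proposition}\label{propagate}
Let $n\geq3$, and let $\Omega$ be strictly convex at $p$. Let $U=(s,a)$ be a smooth solution of $\cL U=0$ for all directions over a neighbourhood of $p$ in $\Omega$, unchanged under $v\mapsto\lambda v$ for $\lambda\neq0$. Suppose that its Cauchy data over $\partial\Omega$ are $(\sigma_0|_{v^\perp},0,0,0)$, with $\sigma_0(p)$ nondegenerate. Then $U=(\sigma|_{v^\perp},0)$ near $p$ in $\Omega$, for a smooth tensor $\sigma$.
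\end{proposition}
\begin{proof}
We use the notation of Section \ref{compare}, with $B$ so small that $U$ is defined over $\Omega\cap B$.

\emph{Step 1: $U$ is a section of $\cF$.} Apply $\pi$ to $U$ at each point, in the scaled frame. This gives a smooth section $\phi_h=(\sigma_h,\kappa_h)$ of $\cF$ over $\Omega\cap B$, whose $C^3$ norm is $O(h^{-C})$. Put
\[
u_h=U-\phi_h,\qquad f_h=\cL u_h=-\cL\phi_h .
\]
By Lemma \ref{source}, $f_h$ is a section of $\cP$, and it is $O(h^{-C})$. The function $u_h$ is even and $\pi u_h=0$.

On $\partial\Omega$ we have $\sigma_h=\sigma_0$. Since $a=a'=a''=0$ over $\partial\Omega$, the full 2-jet of $a$ vanishes at the transversal directions over $\partial\Omega$. By continuity it vanishes at all directions there. So the 2-jet of $\kappa_h$ vanishes on $\partial\Omega$, and $u_h$ has zero Cauchy data over $\partial\Omega$.

Extend $u_h$ and $f_h$ by zero outside $\Omega\cap B$. Then $u_h=Gf_h$ at all points of $B_{2\delta}$, for the velocities in the supports of the $\chi_j$. The $\chi_j$ are admissible, so
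\[
I_{\chi_j}F=0,\qquad\text{where }F=e^{x/h}f_h .
\]
Write $F=F_1+F_2$, where $F_1$ is the restriction of $F$ to $B_\delta$. There is $c_0>0$ with $x\leq-2c_0$ on $\Omega\cap B\setminus B_\delta$. By Corollary \ref{estimate},
\[
\|F_1\|_{L^2}\leq C\sum_j\|I_{\chi_j}F_2\|_{H^{m_j}}\leq C\|F_2\|_{L^2}\leq Ch^{-C}e^{-2c_0/h}.
\]
Return to the unscaled coordinates and frame, at the cost of a power of $h$. On $\Omega'=\Omega\cap B\cap\{x\geq-c_0\}\subset B_\delta$ we get
\[
\|f_h\|_{L^2(\Omega')}\leq Ch^{-C}e^{-c_0/h}\longrightarrow0 .
\]

The function $x$ has no local maximum along geodesics in $B$. So from any point of $\Omega'$, and for any $v$, one of the two half-geodesics in the directions $\pm v$ reaches $\partial\Omega$ inside $\Omega'$, in bounded time. Integrate $\cL u_h=f_h$ along it. The geodesic flow has bounded Jacobians, so $u_h\to0$ in $L^2$ of the sphere bundle over $\Omega'$. Hence the distance from $U(z,\cdot)$ to the finite-dimensional space $\cF$ is zero for almost all $z\in\Omega'$, and by continuity for all. Thus $U=(\sigma|_{v^\perp},\kappa)$ with smooth $\sigma$ and $\kappa$. For $n\geq4$ this ends the proof.

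\emph{Step 2: for $n=3$ we have $\kappa=0$.} Regard $\kappa$ as a scalar, and work near $p$, where $\sigma$ is nondegenerate. By the first equation in \eqref{L}, the proof of Lemma \ref{source}, and Lemma \ref{alg},
\[
\nabla_c\sigma^{ab}=\kappa\,Q^{ab}_c+\mu^a\delta^b_c+\mu^b\delta^a_c
\]
with a smooth tensor $Q$. The Koszul formula gives a tensor $D^a_{bc}=D^a_{cb}$ with $D^a_{ce}\sigma^{eb}+D^b_{ce}\sigma^{ae}=-Q^{ab}_c$. Adding $\nu^a\sigma_{bc}$ to $D$ changes the left side by $\nu^a\delta^b_c+\nu^b\delta^a_c$, and for a suitable $\nu$ it makes $D$ trace-free. The connection $\widetilde\nabla=\nabla+\kappa D$ is then special, and $\sigma$ solves \eqref{met} for $\widetilde\nabla$.

By Remark \ref{sym}, $\widetilde R\sigma=\sigma\widetilde R^T$ on $v^\perp$. The difference $R-\widetilde R$ is a linear combination of $\kappa$ and $\nabla\kappa$ with smooth coefficients. Hence so is $R\sigma-\sigma R^T$. The second equation in \eqref{L} now expresses the symmetric part of $\nabla^3\kappa$ as such a combination, and the Ricci identity does the same for the rest of $\nabla^3\kappa$. So $(\kappa,\nabla\kappa,\nabla^2\kappa)$ satisfies a homogeneous linear ODE along every curve. It vanishes on $\partial\Omega$, so $\kappa=0$.
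\end{proof}

\subsection{Existence of the metric}
In the next theorem the density $\varepsilon$ is arbitrary.

\begin{theorem}\label{extend}
Let $(M,[\nabla])$ be convex and $n\geq3$. Let $\sigma_0$ be a nondegenerate section of $S^2TM|_{\partial M}$ of constant signature, conserved along all geodesics. Suppose that $\sigma_0^{-1}$ satisfies {\rm(ii)}. Then $\sigma_0$ extends to a nondegenerate solution of \eqref{met} on $M$.
\end{theorem}
\begin{proof}
The bivectors $\Pi=\Pi_{\sigma_0}$ define a solution $U=(s,a)$ of $\cL U=0$ on $\Sigma$. It is smooth near geodesics with transversal ends, and by Lemma \ref{fold} near the others.

Suppose that at some point the Cauchy data of $U$ are $(\sigma|_{v^\perp},0,0,0)$ for all $v$. We claim that $\sigma$ is nondegenerate. The Pfaffian of $\Pi$ can be computed at this point or at an end of the geodesic. By \eqref{adj}, $(\operatorname{adj}\sigma)(v,v)$ equals $(\operatorname{adj}\sigma_0)(\gamma',\gamma')$ at the ends. So it has no zeros if $\sigma_0$ is definite, and it takes both signs otherwise, by (ii). But the adjugate of a degenerate $\sigma$ has rank at most one, and can do neither.

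Call $z\in M$ \emph{good} if $U(z,\cdot)=(\sigma|_{v^\perp},0)$ for some $\sigma$. The good points form a closed set. Let $K$ be the closure of its complement, and suppose that $K\neq\emptyset$. Let $p$ be a maximum point on $K$ of the strictly convex function $\varphi$.

If $p\in\partial M$, Proposition \ref{propagate} with $\Omega=M$ shows that all points near $p$ are good. Suppose that $p$ is interior. If $\dd\varphi(p)=0$, then $p$ is a strict local minimum of $\varphi$, hence isolated in $K$. This is impossible, since $K$ is the closure of an open set. So $\Omega=\{\varphi\leq\varphi(p)\}$ is a smooth strictly convex domain near $p$. The points outside $\Omega$ are good. By continuity the Cauchy data over $\partial\Omega$ are $(\sigma|_{v^\perp},0,0,0)$, and $\sigma(p)$ is nondegenerate by the claim. Proposition \ref{propagate} again shows that all points near $p$ are good. In both cases we contradict $p\in K$.

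Thus $U=(\sigma|_{v^\perp},0)$ on $M$, with $\sigma$ smooth and nondegenerate. The first equation in \eqref{L} says that $\sigma|_{v^\perp}$ is parallel along geodesics. By Lemma \ref{alg} this is \eqref{met}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Suppose that $g$ exists. Its geodesics keep their causal type, which gives (ii) and the invariance of $\Sigma^*_\partial$. The formula defining $\alpha$, with $g$ in place of $g_0$, defines a 1-form on the non-null directions in $\Sigma$. The lifted geodesics lie in the kernel of its differential, so this differential is invariant along them. This gives (i).

Conversely, assume (i) and (ii). Normalise $\varepsilon$ as in Proposition \ref{linear}. By that proposition and Theorem \ref{extend}, $g_0^{-1}$ extends to a nondegenerate solution $\sigma$ of \eqref{met}. Proposition \ref{liouville} gives the metric. It equals $g_0$ along $\partial M$, where $|\det\sigma|=1$.
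\end{proof}

\begin{proof}[Proof of Theorem \ref{local}]
A geodesic passing close to $p$ reaches $\partial M$ near $p$ in at least one direction. If it does so in both, $g_0^{-1}$ is conserved along it, by Proposition \ref{linear}. So $\Pi_{g_0^{-1}}$ defines a solution $U$ for all directions over a neighbourhood of $p$ in $M$. It is smooth by Lemma \ref{fold}. Apply Proposition \ref{propagate}, Lemma \ref{alg} and Proposition \ref{liouville}.
\end{proof}

\section{A boundary check list for metrisability}
Theorem \ref{extend} and Remark \ref{sym} give a procedure in which $g_0$ need not be known in advance. Given a convex $(M,[\nabla])$ with $n\geq3$:
\begin{enumerate}
\item Choose any special connection, and compute its geodesics and Jacobi fields.
\item Write down the condition that $\Pi_{\sigma_0}$ agrees at the two ends of each geodesic. This is a system of \emph{linear algebraic} equations for the boundary values $\sigma_0$.
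\item If no smooth nondegenerate solution of constant signature satisfies (ii), then $[\nabla]$ is not metrisable.
\item Otherwise take such a solution. For $v\in TM$, let $q(v,v)$ be the value of $|\det\sigma_0|\,\sigma_0^{-1}(\gamma',\gamma')$ at an end of the geodesic with velocity $v$. This is automatically a nondegenerate quadratic form in $v$.
\item The Levi-Civita connection of $g=|\det q|^{-2/(n-1)}q$ lies in $[\nabla]$. Every metric with this property arises in this way.
\end{enumerate}

Small balls are convex, so the procedure also applies around every point of a smooth projective manifold, however degenerate its curvature is there.

For positive definite $g_0$ the criterion has an optical form. A family of rays crossing $\partial M$ is a \emph{normal congruence} if it is a Lagrangian submanifold for $\omega_0$. Locally this means that $\alpha$ restricts to the differential of a phase function. The Malus--Dupin theorem says that the geodesics of a metric carry normal congruences to normal congruences. We obtain its converse.

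\begin{corollary}
Let $(M,[\nabla])$ be convex, $n\geq3$, and $g_0$ positive definite. If $S$ carries normal congruences to normal congruences, then $[\nabla]$ contains the Levi-Civita connection of a Riemannian metric extending $g_0$.
\end{corollary}
\begin{proof}
At transversal directions $\dd S$ maps Lagrangian planes to Lagrangian planes, so $S^*\omega_0=\lambda\omega_0$. Then $\dd\lambda\wedge\omega_0=0$, and $\lambda$ is locally constant because $\dim\Sigma_\partial\geq4$. The map $S$ fixes the tangential directions, and the pull-back of $\omega_0$ to them is nonzero. So $\lambda=1$, and Theorem \ref{main} applies.
\end{proof}

\section{Examples}\label{examples}

{\bf Example 1.} Local conditions do not decide metrisability on a ball. Take two non-proportional constant Riemannian metrics $g_1,g_2$ on the unit ball. Perturb $g_i$ inside a small interior ball $B_i$, where $B_1$ and $B_2$ have disjoint closures. By \cite{km}, the perturbations can be taken arbitrarily small and such that, on a smaller ball in $B_i$, every quadratic first integral is a constant multiple of $g_i$. Let $\nabla$ be the Levi-Civita connection of $g_i$ on $B_i$, and the flat connection elsewhere. This structure is convex, and is metrisable near every point.

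By \eqref{formula}, a global metric would be a constant multiple of $g_i$ on the smaller ball. Solutions of \eqref{met} on a connected domain are determined by their restrictions to an open set \cite{em}. So outside $B_1\cup B_2$ the metric would be proportional to both $g_1$ and $g_2$, which is impossible. By Theorem \ref{main}, the failure is visible on the boundary: $S$ is not symplectic for any Riemannian $g_0$.

\smallskip
{\bf Example 2.} Conservation of phase space volume cannot replace (i). On the unit ball in $\R^3$ consider the connection with geodesics
\[
x''=f_1\,y'z',\qquad y''=f_2\,x'z',\qquad z''=f_3\,x'y',\qquad f_1+f_2+f_3=0,
\]
where the $f_i$ are small, compactly supported and not all zero. Connections of this shape appear among the examples in \cite{nur}. This one is special for the Euclidean density, and its flow preserves $|v|^2$ and the volume of $T\R^3$. So $S$ preserves $\omega_0\wedge\omega_0$, with $g_0$ Euclidean. If a compatible metric extended $g_0$, then $q=|v|^2$, and by \eqref{formula} the metric would be Euclidean. This would force $f_i=0$. Hence there is no such metric, and $S^*\omega_0\neq\omega_0$.

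\smallskip
{\bf Example 3.} Let $\nabla$ be a Weyl connection for a Riemannian conformal class on a convex $M$, with $n\geq3$. Suppose that $S$ is symplectic for some $g_0$ in this class. Let $\sigma$ be the solution of \eqref{met} given by Theorem \ref{main}. Along a geodesic, both $\sigma|_{v^\perp}$ and the conformal class on $v^\perp$ are parallel up to scale, and they agree at the ends. So they agree on every hyperplane $v^\perp$, and $g$ belongs to the conformal class. Projectively equivalent Weyl connections of one conformal class coincide. Thus $\nabla$ is itself the Levi-Civita connection of $g$.

\smallskip
{\bf Example 4.} Let $F$ be a Finsler metric on a convex $(M,[\nabla])$, with $n\geq3$, whose unparametrised geodesics are those of $\nabla$. Suppose that $F$ is Riemannian along the boundary, $F^2=g_0$. Its Hilbert form $\alpha_F$ restricts to $\alpha$ on $\Sigma_\partial$, so (i) holds and we get a metric $g$. The forms $\dd\alpha_F$ and $\dd\alpha_g$ are pulled back from the space of geodesics and agree on $\Sigma_\partial$, so they are equal. Then $\alpha_F-\alpha_g$ is closed and horizontal, hence the pull-back of a closed 1-form $\beta$ on $M$. Thus $F=\sqrt g+\beta$ throughout $M$.

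\end{document}
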